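\documentclass{article}
\usepackage{amsmath,amsthm,amssymb,parskip}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\nlr}{\nleftrightarrow}
\newcommand{\one}{\mathbf{1}}

\begin{document}
\title{On the order of the phase transition of the random-cluster model in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that for every real $q>2$ the random-cluster model on $\Z^d$ has a first-order phase transition once $d$ is large, with the location and size of the jump given asymptotically by mean-field theory. This was known for integer $q$, through reflection positivity, and for $q$ large in terms of $d$. The jump occurs within a factor $1+e^{-cd}$ of the percolation threshold. The main ingredient is an infrared bound which needs no reflection positivity, obtained by exposing the configuration on a hyperplane. It also shows that the critical free measure has no infinite cluster, for all real $q\ge2$ and all $d\ge4$.
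\end{abstract}

\section{Introduction}

\subsection{The random-cluster model}

Let $G=(V,E)$ be a finite graph, $p\in(0,1)$ and $q\ge1$. The \emph{random-cluster model} on $G$ is the probability measure on sets $\omega\subset E$ of \emph{open} edges with weights
\begin{equation}
p^{|\omega|}(1-p)^{|E\setminus\omega|}q^{k(\omega)},\label{eq:rc}
\end{equation}
where $k(\omega)$ counts the connected components, or \emph{clusters}, of $(V,\omega)$. The case $q=1$ is Bernoulli percolation, and an integer $q\ge2$ gives a representation of the $q$-state Potts model. Our general reference is Grimmett \cite{G}.

Does a macroscopic cluster appear gradually as $p$ grows, or all at once? For the complete graph on $n$ vertices, with $p=\lambda/n$, Bollob\'as--Grimmett--Janson \cite{BGJ} showed that the answer changes at $q=2$. When $q\le2$ the density of the largest cluster is continuous in $\lambda$. When $q>2$ it jumps from $0$ to $\frac{q-2}{q-1}$ at
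\begin{equation}
\lambda_q:=\frac{2(q-1)}{q-2}\log(q-1).\label{eq:lq}
\end{equation}
Our goal is to establish such a jump on the lattice. We state the lattice results first, and then the inequality for finite graphs on which they rest.

\subsection{The random-cluster model on $\Z^d$}

On $\Z^d$, free and wired boundary conditions give rise to infinite-volume measures $\phi^0_p$ and $\phi^1_p$. Set
\[
\theta(p):=\phi^1_p(0\lr\infty),\qquad p_c:=\inf\{p:\theta(p)>0\}.
\]
The model has a \emph{first-order transition} at $p$ if $\phi^0_p\ne\phi^1_p$. Equivalently, its free energy is not differentiable at $p$ \cite[Chapter 4]{G}.

It is conjectured that there is a threshold $Q(d)$ such that the model has a first-order transition, located at $p_c$, when $q>Q(d)$ and has none when $q<Q(d)$. The predicted values are $Q(2)=4$ and $Q(d)=2$ for $d\ge6$; see \cite[Conjecture 6.32]{G}. The planar threshold was established in \cite{DST,DGHMT}, and the transition at $q=2$ is continuous in all dimensions $d\ge3$ \cite{ADS}.

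For $d\ge3$, first-order transitions have been obtained by two routes. The first takes $q$ large. It goes back to Koteck\'y--Shlosman \cite{KS} and was extended to real $q$ by Laanait--Messager--Miracle-Sol\'e--Ruiz--Shlosman \cite{LMMRS}, under a lower bound on $q$ which grows with $d$. The second takes $d$ large: Biskup--Chayes \cite{BC} proved that for each \emph{integer} $q\ge3$ there is a first-order transition in all high dimensions. Their proof relies on the infrared bound of Fr\"ohlich--Simon--Spencer \cite{FSS}, and thus on reflection positivity, which fails for non-integer $q$ \cite{B98}. To our knowledge, no first-order transition was known on $\Z^d$, in any dimension, for any $q\in(2,3)$.

Our main result covers the full range $q>2$.

\begin{thm}\label{thm:main}
For every real $q>2$ there exist $d_0,c>0$ such that for each $d\ge d_0$ the random-cluster model on $\Z^d$ has a first-order transition at a point $p_t=p_t(q,d)$. Moreover, with limits taken as $d\to\infty$:
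\begin{enumerate}
\item $\theta(p)\le e^{-cd}$ for all $p<p_t$, while $\theta(p_t)\to\frac{q-2}{q-1}$.
\item $2dp_t\to\lambda_q$, and $p_c\le p_t\le(1+e^{-cd})p_c$.
\item For an edge $e$,
\[
2d\,\phi^0_{p_t}(e\in\omega)\to\frac{\lambda_q}{q},\qquad
2d\,\phi^1_{p_t}(e\in\omega)\to\frac{\lambda_q}{q}\Big(1+\frac{(q-2)^2}{q-1}\Big).
\]
\end{enumerate}
\end{thm}

\begin{rem}
We do not prove that $p_t=p_c$, which is a further part of the conjecture. The theorem of \cite{BC} for integer $q$ has the same form, in that it bounds the order parameter below the jump by a quantity tending to $0$ with $d$.
\end{rem}

The following estimate takes the place of the infrared bound. Sample $\omega$ from $\phi^1_p$. Give the value $1$ to every infinite cluster. Independently for each finite cluster, give it the value $1$ with probability $1/q$ and the value $0$ otherwise. The \emph{color field} $\sigma\in\{0,1\}^{\Z^d}$ records the value of the cluster of each vertex.

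\begin{thm}\label{thm:IR}
Let $d\ge2$, $q\ge2$ and $p=1-e^{-\beta}\in(0,1)$. For each $1\le i\le d$ and each finitely supported real function $h$ on the hyperplane $\{x\in\Z^d:x_i=0\}$,
\begin{equation}
\E\Big[\Big(\sum_xh_x(\sigma_{x+e_i}-\sigma_{x-e_i})\Big)^2\Big]\le K\sum_xh_x^2,\qquad
K:=\frac{4}{\beta^2}\big(1+(q-1)e^{2d\beta}\big)^3.\label{eq:IR}
\end{equation}
\end{thm}

This has a consequence in fixed dimension. For integer $q$ it follows from \cite{FSS}.

\begin{cor}\label{cor:free}
Let $d\ge4$ and let $q\ge2$ be real. There is $C(q,d)$ such that every box $\Lambda$ of side $L=2n+1$ satisfies
\[
\frac1{|\Lambda|^2}\sum_{x,y\in\Lambda}\phi^0_{p_c}(x\lr y)\le\frac{C(q,d)}{L^{d-3}}.
\]
In particular, $\phi^0_{p_c}(0\lr\infty)=0$.
\end{cor}

\subsection{Sparse exposure on finite graphs}

Hadas and Peled \cite{HP} recently determined the critical fugacity of the hard-core model on $\Z^d$ up to a logarithmic factor. They expose a sparse set of vertices in a finite graph, so that the phase at the neighbors of this set becomes predictable, and weigh the resulting gain against the information spent. Reflections then carry the estimate to $\Z^d$. Our argument also combines exposure and reflection, with an exposure inequality suited to monotone measures.

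\begin{defn}
Let $V$ be finite and let $\mu$ be a probability measure on $\{0,1\}^V$ with full support. Write $\pi_x:=\mu(\sigma_x=1\mid\sigma_{V\setminus\{x\}})$. Call $\mu$ \emph{$\delta$-monotone} if each $\pi_x$ is an increasing function of $\sigma$ with values in $[\delta,1-\delta]$. For $a>0$, say that $y$ is an \emph{$a$-neighbor} of $x$ if $\pi_x-a\sigma_y$ is also increasing.
\end{defn}

\begin{thm}\label{thm:exposure}
Let $\sigma$ be sampled from a $\delta$-monotone measure on $\{0,1\}^V$. Let $A\subset V$, and suppose that each $x\in A$ has an $a$-neighbor $x'\in V\setminus A$. Then for every $h:A\to\R$,
\[
\E\,\Var\Big(\sum_{x\in A}h_x\sigma_{x'}\,\Big|\,\sigma_A\Big)\le\frac{1}{4\delta a^2}\sum_{x\in A}h_x^2.
\]
\end{thm}

Thus, after $A$ is exposed, the spins next to $A$ fluctuate on average as little as independent spins do, up to a constant. This holds even at a critical point or at a point of phase coexistence.

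\subsection{Outline}

Sections \ref{sec:notation} and \ref{sec:prelim} collect notation and standard facts. Part \ref{part:finite} proves Theorem \ref{thm:exposure} by comparing a gain term with a loss term.

Part \ref{part:IR} applies it to the color field, with a hyperplane as the exposed set. The two adjacent layers are then both predictable. By symmetry the two predictions agree, and this gives Theorem \ref{thm:IR}. We deduce Corollary \ref{cor:free}, and show that in high dimensions neighboring colors are almost uncorrelated.

Part \ref{part:jump} inserts this into the free energy functional. The density of the color field must then nearly maximize a double-well function, which forces the jump. Part \ref{part:disc} discusses earlier work and open questions.

\section{Notation}\label{sec:notation}

\textbf{Constants:} $c,C$ are positive constants depending only on $q$, whose values may change between occurrences.

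\textbf{Parameters:} From now on $q\ge2$, and
\[
s:=q-1,\qquad p=1-e^{-\beta},\qquad\lambda:=2d\beta.
\]
We regard $\theta$ as a function of $p$, $\beta$ or $\lambda$ as convenient, and often omit $p$ from the notation.

\textbf{Graphs:} $\Lambda_n:=\{-n,\dots,n\}^d$. For $S\subset\Z^d$, we write $\partial S$ for its edge boundary and $e(S)$ for the number of edges with both endpoints in $S$. The event $x\lr y\nlr\infty$ means that $x$ and $y$ lie in the same finite cluster.

\textbf{Entropy:} $H$ is Shannon entropy, and $H(m)$ is the entropy of a bit with mean $m$.

\textbf{Fourier variables:} $\T:=\R/2\pi\Z$, and $d\xi$ is the uniform probability measure on $\T^d$.

\section{Monotonicity and the free energy functional}\label{sec:prelim}

\begin{fact}[FKG and Holley; see {\cite[Chapter 2]{G}}]\label{fact:FKG}
Let $\sigma$ be sampled from a $\delta$-monotone measure, let $B\subset V$ and let $f,g$ be increasing. Then $\Cov(f,g\mid\sigma_B)\ge0$, and $\E[f\mid\sigma_B]$ is an increasing function of $\sigma_B$.
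\end{fact}

\begin{fact}[Variational principle]\label{fact:var}
Let $W$ be a positive function on a finite set, with sum $Z$. For a random element $S$ of the set, the free energy functional $I(S):=H(S)+\E\log W(S)$ is at most $\log Z$, with equality when $S$ has law $W/Z$.
\end{fact}

We use the following properties of random-cluster measures with cluster weight at least $1$ \cite[Chapters 3--5]{G}. They are monotone and increase with $p$. Free measures increase with the domain, wired measures decrease with it, and $\phi^0_p\le\phi^1_p$ stochastically. The function $\theta$ is right-continuous, and $\phi^0_p(\mathcal A)$ is left-continuous when $\mathcal A$ is an increasing local event or a connection event $\{x\lr y\}$. Under $\phi^0_p$ there is at most one infinite cluster.

\part{Sparse exposure for monotone measures}\label{part:finite}

In this part we work under the assumptions of Theorem \ref{thm:exposure}. For distinct $x,y\in A$ define
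\[
c_{xy}:=\E\,\Cov\big(\sigma_x,\sigma_y\mid\sigma_{A\setminus\{x,y\}}\big).
\]
The correlations which survive the exposure force $c_{xy}$ to be large, while the limited information in an exposed spin forces it to be small.

\section{The gain term}

\begin{lem}\label{lem:gain}
For distinct $x,y\in A$ we have $0\le\E\,\Cov(\sigma_{x'},\sigma_{y'}\mid\sigma_A)\le a^{-2}c_{xy}$.
\end{lem}

\begin{proof}
The first inequality is Fact \ref{fact:FKG}. Let $B=A\setminus\{x,y\}$, and write $\E_B,\Cov_B$ for conditioning on $\sigma_B$. Since $\pi_x=\E[\sigma_x\mid\sigma_{V\setminus\{x\}}]$ and $\pi_x-a\sigma_{x'}$ is increasing, Fact \ref{fact:FKG} gives
\[
\Cov_B(\sigma_x,\sigma_y)=\Cov_B(\pi_x,\sigma_y)\ge a\,\Cov_B(\sigma_{x'},\sigma_y).
\]
As $x'\ne y$, the same argument applies at $y$:
\[
\Cov_B(\sigma_{x'},\sigma_y)=\Cov_B(\sigma_{x'},\pi_y)\ge a\,\Cov_B(\sigma_{x'},\sigma_{y'}).
\]
Finally,
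\[
\Cov_B(\sigma_{x'},\sigma_{y'})=\E_B\Cov(\sigma_{x'},\sigma_{y'}\mid\sigma_A)+\Cov_B\big(\E[\sigma_{x'}\mid\sigma_A],\E[\sigma_{y'}\mid\sigma_A]\big).
\]
The last term is a covariance of increasing functions, so it is non-negative. Combine the three displays and take expectations.
\end{proof}

\section{The loss term}

\begin{lem}\label{lem:loss}
For every $h:A\to[0,\infty)$ we have $\sum_{x\ne y}h_xh_yc_{xy}\le\frac1{8\delta}\sum_xh_x^2$.
\end{lem}

\begin{proof}
Let $\rho_x:=\mu(\sigma_x=1\mid\sigma_{A\setminus\{x\}})$. It is an average of $\pi_x$, so it lies in $[\delta,1-\delta]$. Define the score
\[
\zeta_x:=\frac{\sigma_x}{\rho_x}-\frac{1-\sigma_x}{1-\rho_x}.
\]
Its second moment, the Fisher information of the exposed spin, is
\begin{equation}
\E\zeta_x^2=\E\frac1{\rho_x(1-\rho_x)}\le\frac2\delta.\label{eq:fisher}
\end{equation}

Fix $x\ne y$ and condition on $\sigma_B$, with $B=A\setminus\{x,y\}$. Let $P(i,j)$ be the conditional law of $(\sigma_x,\sigma_y)$, with marginals $P_1,P_2$ and covariance $\gamma\ge0$. Put $\epsilon_{ij}=(-1)^{i+j}$. Then $P_1(i)P_2(j)=P(i,j)-\epsilon_{ij}\gamma$. On the event $(\sigma_x,\sigma_y)=(i,j)$ we have $\zeta_x\zeta_y=\epsilon_{ij}P_1(i)P_2(j)/P(i,j)^2$. As $\sum_{i,j}\epsilon_{ij}=0$,
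\[
\E_B[\zeta_x\zeta_y]=\sum_{i,j}\epsilon_{ij}\frac{P(i,j)-\epsilon_{ij}\gamma}{P(i,j)}=-\gamma\sum_{i,j}\frac1{P(i,j)}\le-16\gamma.
\]
Hence $\E[\zeta_x\zeta_y]\le-16c_{xy}$. Together with (\ref{eq:fisher}), this yields
\[
0\le\E\Big[\Big(\sum_xh_x\zeta_x\Big)^2\Big]\le\frac2\delta\sum_xh_x^2-16\sum_{x\ne y}h_xh_yc_{xy}.\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{thm:exposure}}

Expand the conditional variance. The diagonal terms contribute at most $\frac14\sum h_x^2$. By Lemma \ref{lem:gain}, and Lemma \ref{lem:loss} applied to $|h|$, the other terms contribute at most $\frac1{8\delta a^2}\sum h_x^2$. Necessarily $a\le1$ and $\delta\le\frac12$, so $\frac14\le\frac1{8\delta a^2}$, and the theorem follows.\qed

\part{An infrared bound on $\Z^d$}\label{part:IR}

\section{The color field}

\subsection{Finite volume}

Let $\Lambda\subset\Z^d$ be a box. The wired measure $\phi^1_\Lambda$ is given by (\ref{eq:rc}) on the edges with at least one endpoint in $\Lambda$, where $k(\omega)$ counts only clusters contained in $\Lambda$. Let $Z_\Lambda$ be the sum of its weights. Define $\sigma$ as in the introduction, with clusters that meet $\Lambda^c$ playing the role of infinite clusters. Denote the law of $\sigma$ by $\mu_\Lambda$, and set $S:=\{x:\sigma_x=0\}\subset\Lambda$.

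In the joint weight of $(\omega,\sigma)$, a cluster of value $1$ has weight $1$, a cluster of value $0$ has weight $s$, and all edges of $\partial S$ are closed. Summing over $\omega$ gives
\begin{equation}
\mu_\Lambda(\sigma)=\frac{W(S)}{Z_\Lambda},\qquad W(S):=e^{-\beta|\partial S|}\,Y(S),\label{eq:W}
\end{equation}
where $Y(S)$ is the sum of the weights (\ref{eq:rc}) on the graph induced by $S$, with $s$ in place of $q$. Given $\sigma$, the edges inside $S$ follow the corresponding random-cluster measure, which we call $\psi_S$.

\begin{lem}\label{lem:monotone}
Let $\delta:=(1+se^\lambda)^{-1}$ and $a:=\beta\delta/2$. Then $\mu_\Lambda$ is $\delta$-monotone, and adjacent vertices of $\Lambda$ are $a$-neighbors of each other.
\end{lem}

\begin{proof}
Let $x\in\Lambda$ and $S\subset\Lambda\setminus\{x\}$. Then $\pi_x=1/(1+r(S))$, where $r(S):=W(S\cup\{x\})/W(S)$. Suppose that $x$ has $j$ neighbors in $S$. Sample $\omega$ from $\psi_S$, and independently open each of the $j$ edges from $x$ to $S$ with probability $p$. Let $J$ be the number of clusters of $\omega$ reached by these open edges. Adding $x$ changes the number of clusters by $1-J$, so
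\[
r(S)=e^{-\lambda+2\beta j}\,s\,\E[s^{-J}].
\]
Since $J=0$ with probability $e^{-\beta j}$, we have $e^{-\beta j}\le\E[s^{-J}]\le1$. Thus $se^{-\lambda}\le r(S)\le se^\lambda$, and $\pi_x\in[\delta,1-\delta]$.

Now add a vertex $z\ne x$ to $S$. As $s\ge1$, the measure $\psi_{S\cup\{z\}}$ dominates $\psi_S$, and $s^{-J}$ is increasing in $\omega$. If $z$ is not adjacent to $x$, it follows that $r$ does not decrease. If $z$ is adjacent to $x$, the new edge $xz$ is closed with probability $e^{-\beta}$, so $\E[s^{-J}]$ is multiplied by at least $e^{-\beta}$. The prefactor is multiplied by $e^{2\beta}$, so $\log r$ grows by at least $\beta$. The lemma follows because $-\partial\pi_x/\partial\log r=\pi_x(1-\pi_x)\ge\delta/2$ throughout the relevant range.
\end{proof}

Conditioning on $\omega$, we find that
\begin{equation}
\Cov_{\mu_\Lambda}(\sigma_x,\sigma_y)=\frac{s^2}{q^2}\Cov_{\phi^1_\Lambda}\big(\one_{x\lr\Lambda^c},\one_{y\lr\Lambda^c}\big)+\frac{s}{q^2}\phi^1_\Lambda(x\lr y\nlr\Lambda^c).\label{eq:cov}
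\end{equation}
Both terms on the right are non-negative, the first by the FKG inequality.

\subsection{Infinite volume}

For $x\in\Lambda_j\subset\Lambda_n$,
\[
\theta\le\phi^1_{\Lambda_n}(x\lr\Lambda_n^c)\le\phi^1_{\Lambda_n}(x\lr\Lambda_j^c),
\]
and the right side tends to $\theta$ when $n\to\infty$ and then $j\to\infty$. Consequently, the joint law of the clusters of finitely many vertices converges to their law under $\phi^1$, provided that clusters meeting $\Lambda_n^c$ are recorded as infinite. In particular, $\mu_{\Lambda_n}$ converges to the law $\mu$ of the color field, and (\ref{eq:cov}) holds in the limit with $\infty$ replacing $\Lambda^c$. The measure $\mu$ has all the symmetries of $\Z^d$, and its density is
\begin{equation}
m:=\E\sigma_0=\frac{1+s\theta}{q}.\label{eq:m}
\end{equation}

\begin{lem}\label{lem:limit}
\begin{enumerate}
\item Uniformly over edges $xy$ in $\Lambda_n$, as their distance from $\Lambda_n^c$ tends to infinity, the law of $(\sigma_x,\sigma_y)$ under $\mu_{\Lambda_n}$ approaches its law under $\mu$.
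\item $\Cov_\mu(\sigma_0,\sigma_x)\to0$ as $x\to\infty$.
\end{enumerate}
\end{lem}

\begin{proof}
By (\ref{eq:W}), if $\Lambda'\subset\Lambda$ then $\mu_{\Lambda'}$ is $\mu_\Lambda$ conditioned on $\sigma=1$ outside $\Lambda'$. By Fact \ref{fact:FKG}, whenever $x+\Lambda_j\subset\Lambda_n$ we thus have $\mu\le\mu_{\Lambda_n}\le\mu_{x+\Lambda_j}$ stochastically. Apply this to $\sigma_x$, $\sigma_y$ and $\sigma_x\sigma_y$ to obtain the first item.

For $x\notin\Lambda_j$, condition on the spins outside $\Lambda_j$ in a larger box and let that box grow. This gives $\E_\mu[\sigma_0\sigma_x]\le m\,\E_{\mu_{\Lambda_j}}[\sigma_0]$. The right side tends to $m^2$ as $j\to\infty$, and the covariances are non-negative.
\end{proof}

\section{Reflection}

\begin{proof}[Proof of Theorem \ref{thm:IR}]
Take $n\ge1$ so large that $h$ is supported in $A:=\{x\in\Lambda_n:x_i=0\}$. Sample $\sigma$ from $\mu_{\Lambda_n}$, and set $X_\pm:=\sum_{x\in A}h_x\sigma_{x\pm e_i}$. The reflection $x_i\mapsto-x_i$ preserves $\mu_{\Lambda_n}$, fixes each vertex of $A$ and exchanges $X_+$ with $X_-$. Therefore $X_+$ and $X_-$ have the same conditional mean and variance given $\sigma_A$. By Theorem \ref{thm:exposure} and Lemma \ref{lem:monotone},
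\[
\E(X_+-X_-)^2\le4\,\E\,\Var(X_+\mid\sigma_A)\le\frac1{\delta a^2}\sum_xh_x^2=K\sum_xh_x^2.
\]
Let $n\to\infty$.
\end{proof}

We use the theorem in Fourier form. Let $\nu$ be the spectral measure of the color field, that is, the positive measure on $\T^d$ with
\[
\Cov_\mu(\sigma_x,\sigma_y)=\int e^{\mathrm i\,\xi\cdot(x-y)}\,d\nu(\xi).
\]
Its mass is at most $\frac14$. It has no atoms, by Lemma \ref{lem:limit} and Wiener's lemma. Put $M_i(\xi):=\max_{j\ne i}|\sin\xi_j|$, and note that for $0<t\le1$,
\begin{equation}
\int\one_{M_i<t}\,d\xi=\Big(\frac2\pi\arcsin t\Big)^{d-1}\le t^{d-1}.\label{eq:M}
\end{equation}

\begin{prop}\label{prop:fourier}
Let $F,F_1,\dots,F_d$ be non-negative Borel functions on $\T^d$. Suppose that, for each $i$, $F\le F_i$ and $F_i$ does not depend on $\xi_i$. Then
\[
\int F\,d\nu\le\frac K4\sum_{i=1}^d\int\frac{F_i}{M_i^2}\,d\xi.
\]
\end{prop}

\begin{proof}
Inequality (\ref{eq:IR}) extends to complex $h$ by treating the real and imaginary parts separately. It then says that
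\begin{equation}
4\int g(\xi)\sin^2\xi_i\,d\nu\le K\int g\,d\xi\label{eq:proj}
\end{equation}
whenever $g$ is the squared modulus of a trigonometric polynomial not depending on $\xi_i$. Approximating $\sqrt g$ uniformly, we get (\ref{eq:proj}) for all continuous $g\ge0$ not depending on $\xi_i$. This is a comparison of two measures on $\T^{d-1}$, so it holds for all such Borel $g$ with values in $[0,\infty]$.

The sets $D_i:=\{|\sin\xi_i|\ge M_i,\ \sin\xi_i\ne0\}$ cover all of $\T^d$ except for the finite set $\{0,\pi\}^d$, which is $\nu$-null. Take $g=F_i/M_i^2$, set to $\infty$ where $M_i=0$. Then $F\le g\sin^2\xi_i$ on $D_i$. Apply (\ref{eq:proj}) and sum over $i$.
\end{proof}

\section{Two consequences}

\begin{proof}[Proof of Corollary \ref{cor:free}]
The variance of the average of $\sigma$ over $\Lambda$ is $\int\prod_jf(\xi_j)\,d\nu$, where $f(t):=|L^{-1}\sum_{l=1}^Le^{\mathrm ilt}|^2$ is at most $1$ and has mean $1/L$. Apply Proposition \ref{prop:fourier} with $F_i=\prod_{j\ne i}f(\xi_j)$. Using (\ref{eq:M}) on dyadic scales, and $d\ge4$,
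\[
\int\frac{F_i}{M_i^2}\,d\xi\le L^2\int F_i\,d\xi+\sum_{l\ge0}(2^{l+1}L)^2(2^lL)^{1-d}\le9L^{3-d}.
\]
The variance is thus at most $3KdL^{3-d}$. For $p<p_c$, equation (\ref{eq:cov}) gives
\[
\Cov_\mu(\sigma_x,\sigma_y)=\frac s{q^2}\phi^1_p(x\lr y)\ge\frac s{q^2}\phi^0_p(x\lr y).
\]
Let $p\uparrow p_c\in(0,1)$. Then $K$ stays bounded, and left-continuity yields the first claim. The second follows because $\phi^0_{p_c}(x\lr y)\ge\phi^0_{p_c}(0\lr\infty)^2$, by the FKG inequality and uniqueness of the infinite cluster.
\end{proof}

When $\beta$ is of order $1/d$, the constant $K$ is of order $d^2$. This is affordable, since the frequencies which matter occupy a very small part of $\T^d$. Write
\[
\widehat D(\xi):=\frac1d\sum_{j=1}^d\cos\xi_j,\qquad\kappa:=\Cov_\mu(\sigma_0,\sigma_{e_1}),\qquad\varepsilon_d:=\sqrt{\frac{\log d}d}.
\]

\begin{lem}\label{lem:tail}
Let $d\ge6$ and $\lambda\in[1,q]$. For every $\eta\ge2/d$,
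\begin{equation}
\nu(|\widehat D|>\eta)\le Cd^3e^{-\eta^2d/16}.\label{eq:tail}
\end{equation}
Consequently, $0\le\kappa\le C\varepsilon_d$.
\end{lem}

\begin{proof}
If $|\widehat D|>\eta$ then $|\sum_{j\ne i}\cos\xi_j|>\eta d/2$ for every $i$. Let $F_i$ be the indicator of the latter event. Hoeffding's inequality gives $\int F_i\,d\xi\le2e^{-\eta^2d/8}$. By (\ref{eq:M}) and $d\ge6$, we have $\int M_i^{-4}\,d\xi\le5$. Now (\ref{eq:tail}) follows from Proposition \ref{prop:fourier}, the Cauchy--Schwarz inequality and $K\le Cd^2$.

By symmetry, $\kappa=\int\widehat D\,d\nu\le\eta+\nu(|\widehat D|>\eta)$. Choose $\eta=8\varepsilon_d$.
\end{proof}

\part{The first-order transition}\label{part:jump}

In this part $q>2$ is fixed, so $s>1$.

\section{Deduction of the main result}

Define the mean-field free energy, for $u\in[0,1]$, by
\[
\Psi_\lambda(u):=H(u)+(1-u)\log s-\lambda u(1-u)-\frac\lambda2\Big(1-\frac1s\Big)(1-u)^2.
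\]
We derive Theorem \ref{thm:main} from three propositions, which are proved in the next two sections.

\begin{prop}\label{prop:MF}
For $d\ge6$, $\lambda\in[1,q]$ and an edge $e$,
\begin{gather}
\Psi_\lambda(m)\ge\max\Psi_\lambda-C\varepsilon_d,\label{eq:nearmax}\\
\Big|\frac{\phi^1(e\in\omega)}p-\frac{1+s\theta^2}q\Big|\le C\varepsilon_d.\label{eq:edge}
\end{gather}
\end{prop}

\begin{prop}\label{prop:small}
Let $\lambda_1:=(\lambda_q+q)/2$. There are $\theta_1,c>0$, depending only on $q$, such that for all large $d$ and all $\lambda\in[1,\lambda_1]$, if $\theta\le\theta_1$ then $\theta\le e^{-cd}$.
\end{prop}

\begin{prop}\label{prop:OSSS}
Let $\beta_c$ correspond to $p_c$. There is a universal constant $C_0$ such that if $\theta(\beta)\le\frac12$ then $\beta\le\beta_c\,e^{C_0\theta(\beta)}$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:main}]
\textbf{Step 1: the double well.} We have $\lambda_q=\frac{2s\log s}{s-1}$. The inequalities $1-\frac1s<\log s<\frac12(s-\frac1s)$ show that $2<\lambda_q<q$. In terms of $t=2u-1$,
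\begin{equation}
\Psi_\lambda(u)=H(u)+\frac{\lambda q}{8s}t^2+\frac{(s-1)(\lambda-\lambda_q)}{4s}t+(\text{a term not depending on }u).\label{eq:CW}
\end{equation}
At $\lambda=\lambda_q$ this is an even function of $t$. Its critical points solve $\operatorname{artanh}t=bt$, with $b=\frac{(s+1)\log s}{2(s-1)}$. One solution is $t_*:=\frac{s-1}{s+1}$. Since $\operatorname{artanh}$ is strictly convex on $[0,1)$, the maximizers are exactly $t=\pm t_*$. By (\ref{eq:m}), the values $2m-1=-t_*$ and $2m-1=t_*$ correspond to $\theta=0$ and $\theta=\frac{q-2}{q-1}$ respectively.

\textbf{Step 2: the jump.} Write $t(\lambda):=2m-1$, a non-decreasing and right-continuous function of $\lambda$. Define
\[
\lambda_t:=\inf\{\lambda:t(\lambda)\ge0\},
\]
and let $\beta_t,p_t$ be the corresponding parameters. Fix $0<\epsilon<t_*/2$. By compactness, there is $\gamma\in(0,\epsilon)$ such that $\mathcal I:=[\lambda_q-\gamma,\lambda_q+\gamma]\subset[1,\lambda_1]$ and, for every $\lambda\in\mathcal I$,
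\[
\Psi_\lambda(u)\ge\max\Psi_\lambda-\gamma\quad\Longrightarrow\quad\big||2u-1|-t_*\big|\le\epsilon.
\]
For large $d$, (\ref{eq:nearmax}) therefore gives $\big||t(\lambda)|-t_*\big|\le\epsilon$ for all $\lambda\in\mathcal I$.

At the two endpoints of $\mathcal I$ the sign of $t(\lambda)$ must be that of $\lambda-\lambda_q$. Otherwise, by (\ref{eq:CW}), reversing it would increase $\Psi_\lambda$ by at least $c\gamma$, contradicting (\ref{eq:nearmax}) for large $d$. It follows that
\[
\lambda_t\in\mathcal I,\qquad|t(\lambda_t)-t_*|\le\epsilon,\qquad t(\lambda)\le-t_*+\epsilon\ \text{ for }\lambda<\lambda_t.
\]
As $\epsilon$ was arbitrary, we conclude that, as $d\to\infty$,
\begin{equation}
\lambda_t\to\lambda_q,\qquad\theta(p_t)\to\frac{q-2}{q-1},\qquad\sup_{p<p_t}\theta(p)\to0.\label{eq:limits}
\end{equation}
In particular $2dp_t\to\lambda_q$.

\textbf{Step 3: the three items.} The first item follows from (\ref{eq:limits}), Proposition \ref{prop:small} and the monotonicity of $\theta$.

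For the second, $p_c\le p_t$ because $\theta(p_t)>0$. Proposition \ref{prop:OSSS}, applied as $\beta\uparrow\beta_t$, gives $\beta_t/\beta_c\le\exp(C_0e^{-cd})$. Since $p/\beta$ decreases with $\beta$, we have $p_t/p_c\le\beta_t/\beta_c$. It remains to decrease $c$.

For the third, the wired limit follows from (\ref{eq:edge}) and (\ref{eq:limits}). In the free measure, each edge is open with probability at least $p/q$. By left-continuity, (\ref{eq:edge}) and (\ref{eq:limits}),
\[
\frac{p_t}q\le\phi^0_{p_t}(e\in\omega)\le\lim_{p\uparrow p_t}\phi^1_p(e\in\omega)\le\Big(\frac1q+o(1)\Big)p_t.
\]
The two limits in the third item differ, so $\phi^0_{p_t}\ne\phi^1_{p_t}$ for large $d$.
\end{proof}

\section{Proof of Proposition \ref{prop:MF}}

\subsection{Separating the cycles}

For a set $\omega$ of edges inside $S$, the number of clusters is $|S|-|\omega|+N(\omega)$, where $N(\omega)\ge0$ is the number of independent cycles. Omitting $N$ from the weight (\ref{eq:W}) gives
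\[
W_0(S):=e^{-\beta|\partial S|}\,s^{|S|}\,e^{-\beta'e(S)},\qquad e^{-\beta'}:=1-p+\frac ps.
\]
Note that $d\beta'=\frac\lambda2(1-\frac1s)+O(1/d)$. By definition, $W_0(S)/W(S)=\E_{\psi_S}[s^{-N}]$. Jensen's inequality thus yields
\begin{equation}
\log W_0(S)\le\log W(S)\le\log W_0(S)+\E_{\psi_S}[N]\log s.\label{eq:WW0}
\end{equation}

Let $\Lambda=\Lambda_n$ and sample $S$ from $\mu_\Lambda$. Then $N$ is at most the number of open edges lying on a cycle of a cluster contained in $\Lambda$. Closing such an edge $xy$ multiplies the weight of the configuration by $(1-p)/p$, and leaves $x\lr y\nlr\Lambda^c$. Hence, by (\ref{eq:cov}),
\begin{equation}
\E\big[\E_{\psi_S}[N]\big]\le\frac p{1-p}\cdot\frac{q^2}s\sum_{xy\subset\Lambda}\Cov_{\mu_\Lambda}(\sigma_x,\sigma_y),\label{eq:cycles}
\end{equation}
where the sum is over edges. By Lemma \ref{lem:limit}, the right side is at most $(C\kappa+o(1))|\Lambda|$ as $n\to\infty$.

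\subsection{Bounding the free energy functional}

First apply Fact \ref{fact:var} to independent spins of mean $u$. With the lower bound in (\ref{eq:WW0}), this gives, for every $u\in[0,1]$,
\[
\liminf_{n\to\infty}\frac{\log Z_\Lambda}{|\Lambda|}\ge\Psi_\lambda(u)-\frac Cd.
\]

Next apply it to $\mu_\Lambda$, for which equality holds. Under $\mu$, the endpoints of an edge have different values with probability $2(m(1-m)-\kappa)$, and are both $0$ with probability $(1-m)^2+\kappa$. Use the subadditivity of entropy, the upper bound in (\ref{eq:WW0}), the bound (\ref{eq:cycles}) and Lemma \ref{lem:limit} to get
\begin{align*}
\limsup_{n\to\infty}\frac{\log Z_\Lambda}{|\Lambda|}
&\le H(m)+(1-m)\log s-\lambda\big(m(1-m)-\kappa\big)-d\beta'\big((1-m)^2+\kappa\big)+C\kappa\\
&\le\Psi_\lambda(m)+C\Big(\kappa+\frac1d\Big).
\end{align*}
Comparing the two bounds and using Lemma \ref{lem:tail} proves (\ref{eq:nearmax}).

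\subsection{The edge density}

Let $e=xy$ and work under $\phi^1_\Lambda$, regarding $\Lambda^c$ as a single vertex. Given the other edges, $e$ is open with probability $p$ if they connect $x$ to $y$, and with probability $p/(p+q(1-p))$ if they do not. In both cases this probability equals $p$ times the conditional expectation of $\frac1q+\frac sq\one_{x\lr y}$. Passing to the limit,
\[
\frac{\phi^1(e\in\omega)}p=\frac1q+\frac sq\Big(\theta^2+\Cov\big(\one_{x\lr\infty},\one_{y\lr\infty}\big)+\phi^1(x\lr y\nlr\infty)\Big).
\]
By (\ref{eq:cov}), each of the last two terms lies in $[0,C\kappa]$. Lemma \ref{lem:tail} now gives (\ref{eq:edge}).\qed

\section{Below the jump}

\subsection{Proof of Proposition \ref{prop:small}}

Under $\phi^1_\Lambda$, condition on the edges not incident to $0$. Suppose that they connect $j$ neighbors of $0$ to $\Lambda^c$. Each cluster to which $0$ attaches, the boundary cluster included, contributes a factor $1/q$ to the weight. The attachments to different clusters are therefore independent, and the odds of attaching to the boundary cluster are $(e^{\beta j}-1)/q$. These odds bound the conditional probability that $0\lr\Lambda^c$.

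Let $U$ be the fraction of the neighbors of $0$ which lie in an infinite cluster. Letting $\Lambda$ grow, we obtain
\begin{equation}
\theta\le\frac{\E[e^{\lambda U}-1]}q\le\frac\lambda q\theta+C\,\E U^2.\label{eq:star}
\end{equation}

Let $\nu_\infty$ be the spectral measure of the field $(\one_{x\lr\infty})_x$. Its mass is at most $\theta$. The function $\phi^1(x\lr y\nlr\infty)$ is positive semi-definite, being the covariance of independent signs placed on the finite clusters. Thus (\ref{eq:cov}) implies that $\nu_\infty\le(q/s)^2\nu$. By (\ref{eq:tail}),
\[
\E U^2=\theta^2+\int\widehat D^2\,d\nu_\infty\le(\theta+\eta^2)\theta+Cd^3e^{-\eta^2d/16}.
\]
Choose constants $\theta_1,\eta>0$ so that $C(\theta_1+\eta^2)\le\frac12(1-\lambda_1/q)$, where $C$ is the constant in (\ref{eq:star}). If $\theta\le\theta_1$ then (\ref{eq:star}) gives $\theta\le Cd^3e^{-\eta^2d/16}$, as required.\qed

\subsection{Proof of Proposition \ref{prop:OSSS}}

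This is the mean-field lower bound of Duminil-Copin--Raoufi--Tassion \cite{DRT}. We need its constant to be independent of $d$, so we derive it from their key inequality. Let $T_k(x)$ be the event that $x$ is connected to a vertex at graph distance $k$ from it. By \cite[Lemma 3.2]{DRT}, there is a universal $c_0>0$ such that every monotone measure $\phi$ on the edges of a finite subgraph of $\Z^d$ containing $\Lambda_{2n}$ satisfies
\[
\sum_e\Cov_\phi\big(\one_{T_n(0)},\one_{e\in\omega}\big)\ge c_0\,\frac{n\,\phi(T_n(0))\big(1-\phi(T_n(0))\big)}{\max_{\|x\|_1\le n}\sum_{k=0}^{n-1}\phi(T_k(x))}.
\]

Take $\phi=\phi^1_{\Lambda_{2n}}$, and set $\theta_n:=\phi(T_n(0))$ and $\tau_k:=\phi^1_{\Lambda_k}(T_k(0))$. Both sequences converge to $\theta$, and $\phi(T_k(x))\le\tau_k$ for the relevant $x$ and $k$. The left side above equals $p\,\partial\theta_n/\partial\beta$, and $p\le\beta$. Therefore, for all $\beta\le\beta_2$,
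\[
\frac{\partial\log\theta_n}{\partial\log\beta}\ge c_0\,\frac{1-\theta_n(\beta_2)}{\frac1n\sum_{k<n}\tau_k(\beta_2)}.
\]
Suppose that $0<\theta(\beta_2)\le\frac12$. Integrate and let $n\to\infty$, to find that for $\beta_1<\beta_2$,
\[
\theta(\beta_1)\le\theta(\beta_2)\exp\Big(-\frac{c_0\log(\beta_2/\beta_1)}{2\theta(\beta_2)}\Big).
\]
In particular, lowering $\log\beta$ by $2\theta/c_0$ divides $\theta$ by at least $e$. On iterating this step, $\theta$ tends to $0$ while $\log\beta$ is lowered by at most $4\theta(\beta_2)/c_0$ in total. Hence $\beta_c\ge\beta_2e^{-4\theta(\beta_2)/c_0}$. The case $\theta(\beta_2)=0$ is immediate.\qed

\part{Discussion and open questions}\label{part:disc}

\addtocounter{section}{1}
\setcounter{subsection}{0}

\subsection{Connections with earlier works}

The plan of Parts \ref{part:finite} and \ref{part:IR} resembles that of Hadas--Peled \cite{HP}, but both steps are carried out differently. In \cite{HP} the exposed set is random, the loss is its Shannon entropy, and the passage to $\Z^d$ uses the chessboard estimate. Here the exposed set is a hyperplane and the loss is its Fisher information. Monotonicity turns this into a variance bound, which is strong enough that reflection \emph{symmetry} suffices for the passage to $\Z^d$. The problem of proving infrared bounds without reflection positivity is raised in Biskup's lecture notes \cite{B09}.

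Theorem \ref{thm:exposure} is related to the pinning lemma of Montanari \cite{M} and Raghavendra--Tan \cite{RT}. That lemma holds for arbitrary measures and controls the squares of conditional covariances. We need a bound on their first powers, and this is where monotonicity enters.

Splitting clusters into two colors is a device used by Bollob\'as--Grimmett--Janson \cite{BGJ}. Positive association of the resulting field was proved by H\"aggstr\"om \cite{H} and Kahn--Weininger \cite{KW}, and Lemma \ref{lem:monotone} is a quantitative version of this property. The weight $W_0$ is the two-spin approximation of Bencs--Borb\'enyi--Csikv\'ari \cite{BBC}. The route in Part \ref{part:jump}, from small nearest-neighbor correlations to a near-maximizer of the mean-field free energy and then to a jump, is that of Biskup--Chayes \cite{BC}.

\subsection{Equality of the two thresholds}

It remains to exclude an infinite cluster of density at most $e^{-cd}$ in an exponentially short interval below $p_t$. The only obstacle in the proof of Proposition \ref{prop:small} is the additive error coming from (\ref{eq:tail}). A bound of the form $\nu_\infty(|\widehat D|>\eta)\le o(1)\,\theta$, valid for $p<p_t$, would give $p_t=p_c$.

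\subsection{Low dimensions and small cluster weights}

Theorem \ref{thm:IR} treats one hyperplane at a time, and loses one power of $L$ compared with the classical infrared bound. Recovering it would extend Corollary \ref{cor:free} to $d=3$. Our proof that the color field is monotone uses $q\ge2$, so the range $1<q<2$ is not covered. Finally, our $d_0$ depends on $q$, whereas the conjecture predicts that $d\ge6$ suffices for all $q>2$.

\begin{thebibliography}{99}
\bibitem{ADS} M. Aizenman, H. Duminil-Copin and V. Sidoravicius. Random currents and continuity of Ising model's spontaneous magnetization. \emph{Comm. Math. Phys.} 334, 2015.
\bibitem{BBC} F. Bencs, M. Borb\'enyi and P. Csikv\'ari. Random cluster model on regular graphs. \emph{Comm. Math. Phys.} 399, 2023.
\bibitem{B98} M. Biskup. Reflection positivity of the random-cluster measure invalidated for noninteger $q$. \emph{J. Stat. Phys.} 92, 1998.
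\bibitem{B09} M. Biskup. Reflection positivity and phase transitions in lattice spin models. In \emph{Lecture Notes in Math.} 1970, Springer, 2009.
\bibitem{BC} M. Biskup and L. Chayes. Rigorous analysis of discontinuous phase transitions via mean-field bounds. \emph{Comm. Math. Phys.} 238, 2003.
\bibitem{BGJ} B. Bollob\'as, G. Grimmett and S. Janson. The random-cluster model on the complete graph. \emph{Probab. Theory Related Fields} 104, 1996.
\bibitem{DGHMT} H. Duminil-Copin, M. Gagnebin, M. Harel, I. Manolescu and V. Tassion. Discontinuity of the phase transition for the planar random-cluster and Potts models with $q>4$. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 54, 2021.
\bibitem{DRT} H. Duminil-Copin, A. Raoufi and V. Tassion. Sharp phase transition for random-cluster and Potts models via decision trees. \emph{Ann. of Math.} 189, 2019.
\bibitem{DST} H. Duminil-Copin, V. Sidoravicius and V. Tassion. Continuity of the phase transition for planar random-cluster and Potts models with $1\le q\le4$. \emph{Comm. Math. Phys.} 349, 2017.
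\bibitem{FSS} J. Fr\"ohlich, B. Simon and T. Spencer. Infrared bounds, phase transitions and continuous symmetry breaking. \emph{Comm. Math. Phys.} 50, 1976.
\bibitem{G} G. Grimmett. \emph{The Random-Cluster Model}. Springer, 2006.
\bibitem{HP} D. Hadas and R. Peled. On the critical fugacity of the hard-core model on regular bipartite graphs. arXiv:2603.27144, 2026.
\bibitem{H} O. H\"aggstr\"om. Positive correlations in the fuzzy Potts model. \emph{Ann. Appl. Probab.} 9, 1999.
\bibitem{KW} J. Kahn and N. Weininger. Positive association in the fractional fuzzy Potts model. \emph{Ann. Probab.} 35, 2007.
\bibitem{KS} R. Koteck\'y and S. Shlosman. First-order phase transitions in large entropy lattice models. \emph{Comm. Math. Phys.} 83, 1982.
\bibitem{LMMRS} L. Laanait, A. Messager, S. Miracle-Sol\'e, J. Ruiz and S. Shlosman. Interfaces in the Potts model I: Pirogov--Sinai theory of the Fortuin--Kasteleyn representation. \emph{Comm. Math. Phys.} 140, 1991.
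\bibitem{M} A. Montanari. Estimating random variables from random sparse observations. \emph{European Trans. Telecommunications} 19, 2008.
\bibitem{RT} P. Raghavendra and N. Tan. Approximating CSPs with global cardinality constraints using SDP hierarchies. In \emph{Proc. SODA}, 2012.
\end{thebibliography}

\end{document}
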